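\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{Nevanlinna's Conjecture for Orders near an Integer}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compare a meromorphic function of order $\rho$ with a symmetrized model whose zeros lie on a single ray. Nevanlinna conjectured in 1929 that the model has the fewest zeros and poles relative to its characteristic, and this is known for $\rho\leq 1$. We prove the conjecture, with its exact constant, for all orders in a neighborhood of each positive integer. We also show that the conjectured constant is asymptotically correct as $\rho\to+\infty$. The exact statement for the remaining orders is left open.
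\end{abstract}

\maketitle

\section{Introduction}

The problem studied here goes back to Nevanlinna \cite{Nevanlinna}. For a meromorphic function $f$ in the plane, with characteristic $T(r)$ and counting functions $N(r,a)$, he introduced the quantity
\[
K(f)=\limsup_{r\to+\infty}\frac{N(r,0)+N(r,\infty)}{T(r)}.
\]
He showed that $K(f)>0$ when the order $\rho$ of $f$ is finite and not an integer, and he asked for the best lower bound. Writing $q$ for the integer part of $\rho$, his conjecture reads
\begin{equation}\label{eq:conj}
K(f)\geq k(\rho):=
\begin{cases}
\dfrac{|\sin\pi\rho|}{q+|\sin\pi\rho|} & \text{if } q<\rho\leq q+\frac12,\\[3mm]
\dfrac{|\sin\pi\rho|}{q+1} & \text{if } q+\frac12<\rho<q+1.
\end{cases}
\end{equation}
At positive integers we put $k(\rho)=0$. Equality holds for the Lindel\"of function, the canonical product with zeros at $-j^{1/\rho}$, $j=1,2,\ldots$. For background, see \cite{GO} and \cite{Hayman}.

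Edrei and Fuchs \cite{EF60} proved \eqref{eq:conj} for $\rho<1$. For larger orders they found the correct order of magnitude \cite{EF59}. Hellerstein and Williamson \cite{HW} proved \eqref{eq:conj} for entire functions whose zeros already lie on one ray. Without restrictions on the zeros and poles, the best bound known to us is that of Miles and Shea \cite{MS},
\begin{equation}\label{eq:MS}
K(f)\geq 0.9\,\frac{|\sin\pi\rho|}{\rho+1},\qquad \rho>1.
\end{equation}
They obtained it by solving the analogous $L^2$ problem exactly. We are not aware of any nonintegral $\rho>1$ for which \eqref{eq:conj} has been established.

The conjecture can be read as a comparison principle. The function $\log|f|$ solves a Poisson equation whose data are the zeros and poles, and $T(r)$ is determined by the poles and the maximum of its star function \cite{Baernstein}. The conjecture says that the best data are the symmetrized ones, with all mass on a ray. In \cite{Langford}, Langford proves comparisons of this kind on shells with nonnegative Robin parameters. He symmetrizes the data and compares the star functions of the two solutions by a maximum principle. That argument does not apply directly to growth of order $\rho>1$, because the problem is then indefinite: the Fourier modes below $\rho$ and those above $\rho$ have Green functions of opposite signs. We show that near an integer enough positivity survives to carry out the comparison.

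Our results hold under a slightly weaker assumption than having order $\rho$. We say that $\rho>0$ is \emph{admissible} for $f$ if $\rho$ is finite, the lower order of $f$ is at most $\rho$, and the order of $f$ is at least $\rho$. Our first main result is the following.

\begin{theorem}[Nevanlinna's Conjecture near the Integers]\label{Th:main}
For each integer $n\geq1$ there exists $\eta_n>0$ with the following property. If $|\rho-n|<\eta_n$ and $\rho$ is admissible for the meromorphic function $f$, then
\[
K(f)\geq k(\rho).
\]
In particular, \eqref{eq:conj} holds for every meromorphic function whose order lies within $\eta_n$ of $n$.
\end{theorem}

The Lindel\"of functions show that the bound is attained for each of these nonintegral orders. Our second main result shows that the factor $0.9$ in \eqref{eq:MS} can be replaced by one that tends to $1$.

\begin{theorem}[Nevanlinna's Conjecture for Large Orders, Asymptotic Form]\label{Th:large}
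If $\rho\geq1$ is admissible for $f$, then
\[
K(f)\geq\frac{|\sin\pi\rho|}{\rho+6\sqrt{\rho}\,|\sin\pi\rho|}\geq\frac{k(\rho)}{1+6/\sqrt{\rho}}.
\]
\end{theorem}

These theorems do not settle \eqref{eq:conj} for all orders, and our proof gives no lower bound for $\eta_n$ that is uniform in $n$.

Several of our tools are classical. Passing to a limit along P\'olya peaks follows Anderson and Baernstein \cite{AB}. The dominance of one Fourier mode when $K(f)$ is small goes back to Pfluger \cite{Pfluger} and to Edrei and Fuchs \cite{EF59}. The coefficient bound used for Theorem \ref{Th:large} is that of Miles and Shea. Sampling a kernel at the zeros of $\cos n\theta$ is a device from $L^1$ approximation theory; see Sz.-Nagy \cite{Nagy}.

The new ingredient is the comparison in Theorem \ref{Th:compare}. Near an integer $n$, the set that maximizes the star function is essentially a union of $n$ arcs. To first order the data may be distributed at no cost over $2n$ rays, with zeros and poles alternating. The tie is broken by the values of the solution at the $2n$ endpoints of the arcs. When sampled at those points, the Green kernel has a nonnegative discrete Fourier transform. This takes the place of the maximum principle and singles out one ray.

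The paper is organized as follows. Section 2 describes the symmetrized problem, reduces the theorems to statements about a Poisson equation on a cylinder, and establishes the positivity just mentioned. Section 3 contains the proofs of the main results and a consequence for deficiencies.

\section{Background}

\subsection{Star Functions and the Symmetrized Problem.}
Let $\T=\R/2\pi\mathbb{Z}$. The norms $\|\cdot\|_p$ are taken with respect to $d\theta/2\pi$.

\begin{definition}[Star Function]
For real $v\in L^1(\T)$ and $0\leq t\leq\pi$, put
\[
v^{\bigstar}(t)=\sup_{|A|=2t}\int_A v\,d\theta .
\]
\end{definition}

The maximum of $v^{\bigstar}$ is the integral of $v$ over $\{v>0\}$, and so
\[
\|v\|_1=\frac1\pi\max v^{\bigstar}-\frac{1}{2\pi}v^{\bigstar}(\pi).
\]
This is the quantity we shall compare.

Let $\rho>0$ be nonintegral. The solution of the symmetrized problem is $r^{\rho}h(\theta)$, where
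\[
h(\theta)=\sum_{m\in\mathbb{Z}}\frac{\rho^2}{\rho^2-m^2}e^{im\theta}=\frac{\pi\rho}{\sin\pi\rho}\cos\rho(\pi-\theta),\qquad 0\leq\theta\leq2\pi .
\]
Writing $H=\|h\|_1$, a direct computation gives
\begin{equation}\label{eq:H}
H=\frac{1}{|\sin\pi\rho|}\int_0^{\pi\rho}|\cos t|\,dt,\qquad k(\rho)=\frac{2}{1+H}.
\end{equation}

\subsection{Profiles on the Cylinder.}
We use the variable $x=\log r$, write $\partial=d/dx$, and divide out the growth $e^{\rho x}$. A \emph{source} is a point $(y,\phi,\sigma)\in\R\times\T\times\{\pm1\}$. The sign $\sigma$ distinguishes zeros from poles.

\begin{definition}[Profiles]
A profile of order $\rho$ consists of a locally finite positive measure $\lambda$ on the set of sources, a bounded continuous function $N\geq0$ on $\R$, and real functions $u(x,\cdot)\in L^2(\T)$ whose Fourier coefficients $c_m(x)$ are bounded and continuous in $x$. We require that, as distributions on $\R$,
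\begin{equation}\label{eq:ode}
(\partial+\rho)^2N=\rho^2\nu,\qquad \big((\partial+\rho)^2-m^2\big)c_m=\rho^2\nu_m .
\end{equation}
Here $\nu$ and $\nu_m$ are the projections of $\lambda$ and of $\sigma e^{-im\phi}\lambda$ onto $\R$. We write $M(x)=\|u(x,\cdot)\|_1$.
\end{definition}

The symmetrized profile has $u=h$ and $N=1$, and its $\lambda$ is Lebesgue measure on the line $\{\phi=0,\ \sigma=1\}$. Translating in $x$, rotating in $\theta$, multiplying by a positive constant, and reversing the signs of $u$ and $\sigma$ all take profiles to profiles.

\begin{proposition}[Passage to a Profile]\label{Prop:limit}
Suppose $\rho$ is admissible for $f$ and $K(f)<\kappa\leq1$. Then there is a profile of order $\rho$ with $M(0)>0$ and
\begin{equation}\label{eq:hyp}
M(x)\geq\Big(\frac2\kappa-1\Big)N(x),\qquad x\in\R .
\end{equation}
\end{proposition}

\begin{proof}
Since $\rho$ is admissible, $T$ has P\'olya peaks of order $\rho$ (see \cite{Edrei} and \cite{DS}). That is, there are $r_j\to+\infty$ and $\varepsilon_j\to0$ with
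\[
T(tr_j)\leq(1+\varepsilon_j)t^{\rho}T(r_j),\qquad \varepsilon_j\leq t\leq1/\varepsilon_j .
\]
Let $U_j(x,\theta)$, $T_j(x)$ and $N_j(x)$ be the quotients by $T(r_j)$ of
\[
\log|f(r_je^{x+i\theta})|,\qquad T(r_je^x),\qquad N(r_je^x,0)+N(r_je^x,\infty).
\]
Let $\lambda_j$ place mass $1/T(r_j)$ at $(y,\phi,1)$ for each zero $r_je^{y+i\phi}$ and at $(y,\phi,-1)$ for each pole, counting multiplicity.

The functions $T_j$ and $N_j$ are convex, and $N_j''$ is the projection of $\lambda_j$. On each compact interval, for large $j$, we have $0\leq N_j\leq\kappa T_j$ and $T_j\leq(1+\varepsilon_j)e^{\rho x}$. Along a subsequence, therefore, $T_j$ and $N_j$ converge locally uniformly and $\lambda_j$ converges vaguely to a measure $\lambda_\infty$. The First Main Theorem gives
\[
\|U_j(x,\cdot)\|_1=2T_j(x)-N_j(x)+o(1).
\]

The $m$th Fourier coefficient $F$ of $U_j$ is thus locally bounded, uniformly in $j$ and $m$. Moreover $F''-m^2F$ is the projection of $\sigma e^{-im\phi}\lambda_j$. Hence $F$ is locally Lipschitz, uniformly in $j$. Green's formula on $[x-1,x+1]$ shows that $F(x)=O(1/|m|)$, again uniformly in $j$. Along a further subsequence, $U_j(x,\cdot)$ converges in $L^2(\T)$ for every $x$.

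Put $u=e^{-\rho x}\lim U_j$, $N=e^{-\rho x}\lim N_j$ and $\lambda=\rho^{-2}e^{-\rho y}\lambda_\infty$. Then \eqref{eq:ode} and \eqref{eq:hyp} hold. Also $M\leq2$, $N\leq1$, and $M(0)\geq2-\kappa$.
\end{proof}

For nonintegral $\rho$, write $y^-=\max(-y,0)$ and define $\Gamma_m(y)=\rho^2e^{\rho y}G_m(y)$, where
\[
G_0(y)=y^-,\qquad
G_m(y)=\begin{cases}\dfrac{\sinh(my^-)}{m}&\text{if }0<|m|<\rho,\\[3mm]-\dfrac{e^{-|my|}}{2|m|}&\text{if }|m|>\rho.\end{cases}
\]
Each $\Gamma_m$ has constant sign and has integral $\rho^2/(\rho^2-m^2)$.

\begin{proposition}[Green Representation]\label{Prop:green}
Every profile of nonintegral order satisfies
\begin{equation}\label{eq:mass}
\nu([x-1,x])\leq\rho^{-2}e^{2\rho}N(x+1),
\end{equation}
as well as
\[
N(x)=\int\Gamma_0(y-x)\,d\nu(y),\qquad c_m(x)=\int\Gamma_m(y-x)\,d\nu_m(y).
\]
\end{proposition}

\begin{proof}
The function $e^{\rho x}N$ is convex, is nonnegative, and tends to $0$ at $-\infty$. Its second derivative is $\rho^2e^{\rho x}\nu$. Its right derivative at $x$ is at most its value at $x+1$, which gives \eqref{eq:mass}. The integrals above therefore define bounded solutions of \eqref{eq:ode}, and the homogeneous equations have no nonzero bounded solutions.
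\end{proof}

\subsection{Orders near an Integer: Kernels and Positivity.}\label{Sub:near}
Fix an integer $n\geq1$ and let $\rho=n+\eta$ with $0<|\eta|\leq1/4$. From here through the proof of Theorem \ref{Th:main}, the positive constants $C$, $c$, and those implied by $O(\cdot)$, depend only on $n$. The phrase ``$\eta$ is small'' means that $|\eta|$ is below a bound depending only on $n$. Put
\[
\Lambda=\frac{\rho^2}{\rho^2-n^2},\qquad\text{so that}\qquad \frac{c}{|\eta|}\leq|\Lambda|\leq\frac{C}{|\eta|}.
\]
We remove the resonant modes from the Green kernel by setting
\[
\Gamma(y,\theta)=\sum_{|m|\neq n}\Gamma_m(y)e^{im\theta}.
\]
Explicitly, $\rho^{-2}e^{-\rho y}\Gamma(y,\theta)$ equals
\[
\log\big|1-e^{-|y|+i\theta}\big|+\sum_{m=1}^n\frac{e^{-m|y|}\cos m\theta}{m}+\sum_{|m|<n}G_m(y)e^{im\theta}.
\]
Define two weights by
\[
E(y)=e^{\rho y}\big(G_{n-1}(y)+e^{-(n+1)|y|}\big),\qquad W(y)=e^{-|y|/2}.
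\]
We call a function $J$ on $\R$ \emph{regular} if it is continuous, is $C^2$ on each of $(-\infty,0]$ and $[0,+\infty)$, and satisfies $|J|+|J'|+|J''|\leq CW$. Both $E$ and $W$ are regular.

The following facts can be read off from the explicit formula when $|y|\leq1$, and from the series when $|y|\geq1$. First,
\begin{equation}\label{eq:ker}
\|\Gamma(y,\cdot)\|_3\leq CE(y),\qquad |\Gamma(y,\theta)|\leq CE(y)\Big(1+\log^+\frac{1}{|y|}\Big).
\end{equation}
Second, if $\operatorname{dist}(\theta,2\pi\mathbb{Z})\geq\pi/(12n)$, then
\begin{equation}\label{eq:smooth}
|\partial_\theta^l\Gamma(y,\theta)|\leq CE(y)\quad\text{and}\quad\partial_\theta^l\Gamma(\cdot,\theta)\text{ is regular},\qquad 0\leq l\leq3 .
\end{equation}

Given a profile, put $a=c_n/\Lambda$ and $b=|a|$. By Proposition \ref{Prop:green},
\begin{equation}\label{eq:split}
u(x,\theta)=2\Lambda\re\big(a(x)e^{in\theta}\big)+\int\sigma\,\Gamma(y-x,\theta-\phi)\,d\lambda .
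\end{equation}
In particular $h=V+w_*$, where
\[
V(\theta)=2\Lambda\cos n\theta,\qquad w_*(\theta)=\int\Gamma(y,\theta)\,dy .
\]
From \eqref{eq:ker} we deduce
\begin{equation}\label{eq:crude}
M(x)\leq\frac4\pi|\Lambda|\,b(x)+C\int W(y-x)\,d\nu(y),\qquad \Big|H-\frac4\pi|\Lambda|\Big|\leq C .
\end{equation}

We now sample at the zeros $\theta_\alpha=(\alpha+\frac12)\pi/n$ of $V$, where $\alpha\in\mathbb{Z}/2n\mathbb{Z}$. For a real function $\varphi$, put
\[
\mathcal F_l(\varphi)=\frac1{2n}\sum_\alpha\varphi(\theta_\alpha)e^{-il\theta_\alpha},\qquad
Q(\varphi)=\sum_\alpha\varphi(\theta_\alpha)^2=2n\sum_{l=-n+1}^{n}|\mathcal F_l(\varphi)|^2 .
\]
The modes of $\Gamma$ do not all have the same sign, but the modes of its samples do.

\begin{proposition}[Positivity of the Sampled Kernel]\label{Prop:pos}
The functions $\gamma_l(y)=\mathcal F_l(\Gamma(y,\cdot))$ are regular and nonnegative for $-n<l\leq n$. Moreover, $\gamma_{n-1}\geq cE$.
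\end{proposition}

\begin{proof}
Regularity follows from \eqref{eq:smooth}, so we may assume $y\neq0$. Since $e^{2in\theta_\alpha}=-1$, we have $\gamma_l=\sum_j(-1)^j\Gamma_{l+2nj}$, with the indices $\pm n$ omitted. When $l=n$, the terms $j$ and $-j-1$ cancel, so $\gamma_n=0$. When $|l|<n$,
\[
\frac{\gamma_l(y)}{\rho^2e^{\rho y}}=G_l(y)+\sum_{j\geq1}(-1)^{j+1}\frac{e^{-(2nj-l)|y|}}{2(2nj-l)}+\sum_{j\geq1}(-1)^{j+1}\frac{e^{-(2nj+l)|y|}}{2(2nj+l)}.
\]
Here $G_l\geq0$, and both series alternate with decreasing terms, so their sums are nonnegative. For $l=n-1$, the first series is at least
\[
\Big(\frac{1}{2(n+1)}-\frac{1}{2(3n+1)}\Big)e^{-(n+1)|y|}.\qedhere
\]
\end{proof}

\section{Proofs of Main Results}

We begin with the comparison on a single circle, keeping the notation of Section \ref{Sub:near}. For a source, put $\chi=\sigma e^{-in\phi}$. Where $b(x)>0$, let $\omega(x)=a(x)/b(x)$ and define the \emph{defect}
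\begin{align*}
D(x)=|N(x)-b(x)|&+\int W(y-x)\,|N(y)-b(x)|\,dy\\
&+\int W(y-x)\,|\chi-\omega(x)|^2\,d\lambda .
\end{align*}
The defect does not detect how the sources are distributed among the $2n$ rays on which $\chi=\omega(x)$.

\begin{theorem}[Comparison with the Symmetrized Profile]\label{Th:compare}
If $\eta$ is small, then every profile of order $\rho=n+\eta$ satisfies
\[
M(x)\leq Hb(x)+CD(x)
\]
at each point $x$ where $b(x)>0$.
\end{theorem}

\begin{proof}
We proceed in six steps.

{\bf Step 1: Reductions.} After translating, rotating and scaling, we may assume that $x=0$ and $a(0)=1$. Write $D=D(0)$. By \eqref{eq:ode},
\[
\nu-dy=\rho^{-2}(\partial+\rho)^2(N-1).
\]
Let $J$ be regular and integrate by parts twice. The corner of $J$ at $0$ contributes a multiple of $N(0)-1$, and we obtain
\begin{equation}\label{eq:parts}
\int J\,d\nu=\int J\,dy+O(D).
\end{equation}
In particular $\int W\,d\nu\leq C(1+D)$, so \eqref{eq:crude} gives $M(0)\leq H+C(1+D)$. This proves the theorem when $D\geq c_0$, for any fixed $c_0>0$. We therefore assume $D\leq c_0\leq1$, with $c_0$ to be chosen below.

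Call a source \emph{good} if $|\chi-1|\leq1$. For a good source there are unique $j\in\mathbb{Z}/2n\mathbb{Z}$ and $|t|\leq\pi/(3n)$ with
\[
\phi=\frac{j\pi}{n}+t,\qquad\sigma=(-1)^j .
\]
We say that the source \emph{belongs to ray $j$}. Since $|t|\leq C|\chi-1|$,
\begin{equation}\label{eq:good}
\int_{\text{good}}t^2\,W\,d\lambda+\int_{\text{not good}}W\,d\lambda\leq CD .
\end{equation}

Let $m_j$ be the integral of $E\,d\lambda$ over the good sources that belong to ray $j$. By \eqref{eq:parts} and \eqref{eq:good}, $\sum m_j=\int E\,dy+O(D)$. We fix $c_0$ so that $c\leq\sum m_j\leq C$. Replacing $u(x,\theta)$ by $(-1)^ju(x,\theta+j\pi/n)$ permutes the rays and preserves $a$, $M$ and $D$. We may thus assume that $m_0$ is the largest of the $m_j$. Then
\begin{equation}\label{eq:S}
m_0\geq c,\qquad S:=\sum_{j\neq0}m_j\leq C .
\end{equation}

Let $w=\int_{\text{good}}\sigma\,\Gamma(y,\cdot-\phi)\,d\lambda$. By \eqref{eq:split}, \eqref{eq:ker} and \eqref{eq:good},
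\[
M(0)\leq\|V+w\|_1+CD .
\]
With $g=\sgn V$, every real $\varphi\in L^1(\T)$ satisfies
\begin{equation}\label{eq:LR}
\|V+\varphi\|_1=\frac4\pi|\Lambda|+L(\varphi)+R(\varphi),
\end{equation}
where
\[
L(\varphi)=\frac1{2\pi}\int_\T g\varphi\,d\theta,\qquad R(\varphi)=\frac1{2\pi}\int_\T\big(|V+\varphi|-g(V+\varphi)\big)\,d\theta .
\]
The first two terms of \eqref{eq:LR} come from testing the star function with the set $\{V>0\}$. The term $R$ is the gain from choosing the best set, and its integrand is nonnegative. We compare $L(w)$ with $L(w_*)$, and $R(w)$ with $R(w_*)$.

{\bf Step 2: The Linear Term.} Put $Z(y,t)=L(\Gamma(y,\cdot-t))$. Since $g(\theta+j\pi/n)=(-1)^jg(\theta)$, we have
\[
L(w)=\int_{\text{good}}Z(y,t)\,d\lambda .
\]
The function $Z$ is even in $t$, and $\partial_tZ$ is a signed sum of the terms $\pi^{-1}\Gamma(y,\theta_\alpha-t)$. So \eqref{eq:smooth} gives $Z(y,t)=Z(y,0)+O(t^2E(y))$ for $|t|\leq\pi/(3n)$. The Fourier series of $g$ yields
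\[
Z(y,0)=-\frac{2\rho^2\sgn\Lambda}{\pi n}\,e^{\rho y}\int_0^{e^{-n|y|}}\frac{\arctan s-s}{s}\,ds ,
\]
which is regular. By \eqref{eq:good} and \eqref{eq:parts},
\begin{equation}\label{eq:linear}
L(w)=L(w_*)+O(D).
\end{equation}

{\bf Step 3: The Remainder away from the Nodes.} Let $I$ be the union of the closed arcs of radius $\pi/(12n)$ about the points $\theta_\alpha$. Let $R_I$ be the part of the integral defining $R$ that is taken over $I$. We claim that
\begin{equation}\label{eq:away}
R(w)\leq R_I(w)+CD .
\end{equation}

Testing $\nu$ against a smooth bump of width $s$, as in Step 1, gives
\[
\nu([-s,s])\leq Cs+CDs^{-2},\qquad 0<s\leq1 .
\]
With $s_0=D^{1/3}$, it follows that $\nu([-s,s])\leq Cs$ for $s_0\leq s\leq1$. By the second bound in \eqref{eq:ker}, the sources with $|y|>s_0$ contribute at most $C$ to $|w|$. Let $\widetilde w$ be the contribution of the remaining good sources. The first bound in \eqref{eq:ker} gives $\|\widetilde w\|_3\leq Cs_0$.

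Outside $I$ we have $|V|\geq c|\Lambda|$. For small $\eta$, the integrand of $R(w)$ there is at most
\[
2(|w|-|V|)^+\leq2(|\widetilde w|-1)^+\leq2|\widetilde w|^3 .
\]
This proves \eqref{eq:away}.

{\bf Step 4: The Remainder near the Nodes.} In Steps 4--6, $\|\cdot\|$ denotes the norm of $C^1(I)$. The angle of every good source is at distance at least $\pi/(12n)$ from $I$, so \eqref{eq:smooth} applies. All the functions at which we evaluate $R_I$ lie in a fixed ball $\|\varphi\|\leq C$.

For such $\varphi$ and small $\eta$, the function $V+\varphi$ has exactly one zero $\theta_\alpha+t_\alpha(\varphi)$ in each arc of $I$. Since $|V'(\theta_\alpha)|=2n|\Lambda|$, we have
\[
t_\alpha(\varphi)=-\frac{\varphi(\theta_\alpha)}{V'(\theta_\alpha)}+O(\eta^2),\qquad |t_\alpha(\varphi_1)-t_\alpha(\varphi_0)|\leq C|\eta|\,\|\varphi_1-\varphi_0\| .
\]
The derivative of $R_I$ at $\varphi$ in the direction $\psi$ is
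\[
R_I'(\varphi)\psi=-\frac1\pi\sum_\alpha\sgn V'(\theta_\alpha)\int_{\theta_\alpha}^{\theta_\alpha+t_\alpha(\varphi)}\psi\,d\theta .
\]
Consequently,
\begin{equation}\label{eq:deriv}
\|R_I'(\varphi)\|\leq C|\eta|,\qquad\|R_I'(\varphi_1)-R_I'(\varphi_0)\|\leq C|\eta|\,\|\varphi_1-\varphi_0\| ,
\end{equation}
and
\[
R_I'(\varphi)\psi=\frac{1}{2\pi n|\Lambda|}\sum_\alpha\varphi(\theta_\alpha)\psi(\theta_\alpha)+O(\eta^2\|\psi\|).
\]
Integrating along a segment gives
\begin{equation}\label{eq:quad}
R_I(\varphi_1)-R_I(\varphi_0)=\frac{Q(\varphi_1)-Q(\varphi_0)}{4\pi n|\Lambda|}+O\big(\eta^2\|\varphi_1-\varphi_0\|\big).
\end{equation}

{\bf Step 5: Symmetrization of the Rays.} Move each good source onto its ray, and let
\[
w_0=\int_{\text{good}}(-1)^j\,\Gamma\Big(y,\cdot-\frac{j\pi}{n}\Big)\,d\lambda .
\]
By \eqref{eq:smooth} and \eqref{eq:good}, $w_0$ differs from $\int\Gamma(y,\cdot)\,d\nu$ by $O(S+D)$ in $C^1(I)$. So \eqref{eq:parts} gives
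\begin{equation}\label{eq:w0}
\|w_0-w_*\|\leq C(S+D).
\end{equation}

Next,
\[
\mathcal F_l(w_0)=\int_{\text{good}}(-1)^je^{-ilj\pi/n}\,\gamma_l(y)\,d\lambda .
\]
By Proposition \ref{Prop:pos} and \eqref{eq:parts},
\[
|\mathcal F_l(w_0)|\leq\int\gamma_l\,d\nu=\mathcal F_l(w_*)+O(D),\qquad -n<l\leq n .
\]
For $l=n-1$ we can say more. Let $p_j$ be the integral of $\gamma_{n-1}\,d\lambda$ over the good sources that belong to ray $j$, so that $p_j\geq cm_j$. Then $\mathcal F_{n-1}(w_0)=\sum p_je^{ij\pi/n}$, and hence
\[
|\mathcal F_{n-1}(w_0)|^2\leq\Big(\sum_jp_j\Big)^2-2\Big(1-\cos\frac\pi n\Big)p_0\sum_{j\neq0}p_j .
\]
Using \eqref{eq:S} and summing over $l$, we find
\[
Q(w_0)\leq Q(w_*)-cS+CD .
\]
Together with \eqref{eq:quad} and \eqref{eq:w0}, this yields
\begin{equation}\label{eq:rays}
R_I(w_0)\leq R_I(w_*)-c|\eta|S+C\eta^2S+CD .
\end{equation}

{\bf Step 6: Returning the Sources to Their Positions.} By Taylor's formula in $t$ and \eqref{eq:good}, we have $\|w-w_0-w_1\|\leq CD$, where
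\[
w_1=-\int_{\text{good}}(-1)^j\,t\,\partial_\theta\Gamma\Big(y,\cdot-\frac{j\pi}{n}\Big)\,d\lambda .
\]
The Cauchy--Schwarz inequality gives $\|w_1\|\leq C\sqrt D$. It also shows that the rays $j\neq0$ contribute at most $C\sqrt{SD}$ to this norm. The contribution of ray $0$ is an odd function of $\theta$. Since $V$ and $w_*$ are even, $R_I'(w_*)$ annihilates odd functions. Therefore \eqref{eq:deriv}, \eqref{eq:w0} and \eqref{eq:S} give
\begin{align*}
R_I(w)&\leq R_I(w_0)+R_I'(w_0)w_1+CD\\
&\leq R_I(w_0)+R_I'(w_*)w_1+C|\eta|(S+D)\sqrt D+CD\\
&\leq R_I(w_0)+C|\eta|\sqrt{SD}+CD\\
&\leq R_I(w_0)+\eta^2S+CD .
\end{align*}

For small $\eta$, the term $-c|\eta|S$ in \eqref{eq:rays} absorbs both multiples of $\eta^2S$. Hence, by \eqref{eq:away},
\[
R(w)\leq R_I(w_*)+CD\leq R(w_*)+CD .
\]
Combining this with \eqref{eq:linear} and \eqref{eq:LR}, we conclude that
\[
M(0)\leq\|V+w_*\|_1+CD=H+CD .\qedhere
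\]
\end{proof}

To prove our first main result, we average the comparison over the radii. The point is that $H$ has size $1/|\eta|$, while the coefficient of the defect stays bounded.

\begin{proof}[Proof of Theorem \ref{Th:main}]
There is nothing to prove if $\rho=n$. Let $\rho=n+\eta$ with $\eta\neq0$ small, and suppose that $K(f)<\kappa<k(\rho)$. By Proposition \ref{Prop:limit} and \eqref{eq:H}, there are a profile and a number $\xi>0$ with
\begin{equation}\label{eq:false}
M(0)>0,\qquad M\geq(1+\xi)HN\quad\text{on }\R .
\end{equation}
We derive a contradiction in four steps.

{\bf Step 1: The Resonant Mode Varies Slowly.} Put $\tau=\rho+n$ and $P(s)=\tau e^{-\tau s}$ for $s>0$, with $P=0$ otherwise. Equation \eqref{eq:ode} for $c_n$ reads $(\partial+\tau)(\partial+\eta)a=\eta\tau\nu_n$. Since $a$ is bounded, it follows that
\begin{equation}\label{eq:a}
a'=\eta(\beta-a)\quad\text{a.e.},\qquad\text{where }\beta(x)=\int P(x-y)\,\chi\,d\lambda .
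\end{equation}

For a bounded function $F\geq0$, write $F^{e}(x)=\sup_ye^{-|x-y|/4}F(y)$, and note that $(F^e)^e=F^e$. By \eqref{eq:mass},
\[
|\beta(x)|\leq C\int W(y-x)\,d\nu(y)\leq CN^e(x).
\]
So \eqref{eq:false} and \eqref{eq:crude} give $N\leq Cb+C|\eta|N^e$. For small $\eta$ it follows that $N^e\leq Cb^e$, and then $|a'|\leq C|\eta|b^e$. The function $b$ is not identically zero, since otherwise $N$, $\nu$ and $M$ would vanish.

We claim that $b^e=b$. Fix $x$, and let $y$ attain the supremum defining $b^e(x)$. Then $b^e(y)=b(y)>0$, so $|b'|\leq C|\eta|b(y)$ near $y$. If $y\neq x$ and $C|\eta|<1/4$, then moving $y$ slightly toward $x$ increases $e^{-|x-y|/4}b(y)$. This is impossible, and the claim follows. Thus
\begin{equation}\label{eq:harnack}
b>0,\qquad b(y)\leq e^{|x-y|/4}b(x),\qquad N\leq Cb,\qquad \nu([x-1,x])\leq Cb(x).
\end{equation}

{\bf Step 2: Averages.} For $0<\varepsilon\leq1/8$, put
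\[
\langle F\rangle=\int F(x)e^{-\varepsilon|x|}\,dx .
\]
Translating a nonnegative $F$ by $s$ changes $\langle F\rangle$ by a factor of at most $e^{\varepsilon|s|}$. Define
\[
d=b-N,\qquad\Theta(x)=\int P(x-y)\,|\chi-\omega(x)|^2\,d\lambda .
\]
The functions $b$, $d$, $\Theta$ and $D$ are bounded. Since $\re(\bar\omega\chi)=1-\frac12|\chi-\omega|^2$, equation \eqref{eq:a} gives
\begin{equation}\label{eq:b}
b'=\eta\Big(P*\nu-\frac12\Theta-b\Big).
\end{equation}

Both $P*\nu$ and $N$ are convolutions of $\nu$ with exponentially decaying probability densities. Hence $\langle P*\nu\rangle=(1+O(\varepsilon))\langle N\rangle$. Also $|\langle b'\rangle|\leq\varepsilon\langle b\rangle$. Averaging \eqref{eq:b}, we obtain
\begin{equation}\label{eq:mean}
\langle d\rangle+\frac12\langle\Theta\rangle=O(\mathcal E),\qquad\text{where }\mathcal E=\frac{\varepsilon}{|\eta|}\langle b\rangle .
\end{equation}

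{\bf Step 3: Control of the Defect.} We show that
\begin{equation}\label{eq:defect}
\langle D\rangle\leq C\big(\langle|d|\rangle+\langle\Theta\rangle\big).
\end{equation}
The first term of $D$ is $|d|$.

For the second term, write $\rho^2\nu=\big((\partial+\tau)(\partial+\eta)+n^2\big)N$. This gives
\[
P*\nu=\frac{\tau}{\rho^2}N'+\frac1\Lambda N+\Big(1-\frac1\Lambda\Big)P*N .
\]
Substituting in \eqref{eq:b} and using $\eta\tau/\rho^2=1/\Lambda$, we find
\[
\Big(b-\frac N\Lambda\Big)'=\eta\Big(-\frac d\Lambda+\Big(1-\frac1\Lambda\Big)(P*N-b)-\frac12\Theta\Big)=O(|\eta|D).
\]
Now $b-N/\Lambda=(n^2/\rho^2)\,b+d/\Lambda$, and so
\[
|N(y)-b(x)|\leq C\Big(|d(x)|+|d(y)|+|\eta|\,\Big|\int_x^yD\Big|\Big).
\]
The average of the second term of $D$ is thus at most $C\langle|d|\rangle+C|\eta|\langle D\rangle$.

For the third term, \eqref{eq:a} gives $b|\omega'|=|\eta|\,|\im(\bar\omega\beta)|$. By the Cauchy--Schwarz inequality and \eqref{eq:harnack},
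\[
|\im(\bar\omega\beta)|^2\leq\Theta\cdot(P*\nu)\leq Cb\,\Theta .
\]
Hence $b|\omega'|^2\leq C\Theta$. Using \eqref{eq:harnack} again,
\[
b(s)\,|\omega(x)-\omega(s)|^2\leq C|x-s|\,e^{|x-s|/4}\,\Big|\int_x^s\Theta\Big| .
\]
For a source with first coordinate $y$, we have
\[
|\chi-\omega(x)|^2\leq2\int_y^{y+1}\big(|\chi-\omega(s)|^2+|\omega(s)-\omega(x)|^2\big)\,ds .
\]
The third term of $D(x)$ is therefore at most
\[
C\int W(s-x)\big(\Theta(s)+b(s)|\omega(x)-\omega(s)|^2\big)\,ds .
\]
Since $\frac14+\varepsilon\leq\frac38<\frac12$, the average of this expression is at most $C\langle\Theta\rangle$. For small $\eta$ the term $C|\eta|\langle D\rangle$ can be absorbed, and \eqref{eq:defect} follows.

{\bf Step 4: Conclusion.} Theorem \ref{Th:compare}, \eqref{eq:false} and the bound $H\geq c/|\eta|$ give
\[
d\geq\xi N-C|\eta|D\quad\text{on }\R .
\]
In particular $|d|\leq d+C|\eta|D$. Averaging these two inequalities and using \eqref{eq:mean}, we obtain
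\[
\langle|d|\rangle+\langle\Theta\rangle+\xi\langle N\rangle\leq C|\eta|\langle D\rangle+C\mathcal E .
\]
By \eqref{eq:defect}, the term $C|\eta|\langle D\rangle$ can be absorbed on the left once $\eta$ is small. This last condition on $\eta$, like the earlier ones, involves only $n$. Therefore
\[
\langle b\rangle\leq\langle|d|\rangle+\langle N\rangle\leq C\Big(1+\frac1\xi\Big)\frac{\varepsilon}{|\eta|}\langle b\rangle .
\]
Since $0<\langle b\rangle<+\infty$, this is false for sufficiently small $\varepsilon$.
\end{proof}

Theorem \ref{Th:main} gives the sharp bound for the sum of two deficiencies
\[
\delta(z,f)=1-\limsup_{r\to+\infty}\frac{N(r,z)}{T(r)} .
\]

\begin{corollary}
Let $f$ be meromorphic of order $\rho$, where $|\rho-n|<\eta_n$ for some integer $n\geq1$. Then for any two distinct values $z_1,z_2\in\mathbb{C}\cup\{\infty\}$,
\[
\delta(z_1,f)+\delta(z_2,f)\leq2-k(\rho).
\]
If $f$ is entire, then $\delta(z,f)\leq1-k(\rho)$ for every finite $z$.
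\end{corollary}

\begin{proof}
A M\"obius transformation changes $T(r)$ by a bounded amount, so we may take $z_1=0$ and $z_2=\infty$. Then $\delta(0,f)+\delta(\infty,f)\leq2-K(f)$. For entire $f$ we have $\delta(\infty,f)=1$.
\end{proof}

We next prove our second main result.

\begin{proof}[Proof of Theorem \ref{Th:large}]
We may assume that $\rho$ is not an integer and that $K(f)<1$. Choose $\kappa$ with $K(f)<\kappa\leq1$, and take the profile given by Proposition \ref{Prop:limit}. Since $M(0)>0$, Proposition \ref{Prop:green} shows that $N$ is not identically zero. We normalize so that $\sup N=1$.

{\bf Step 1: The Coefficient Bound of Miles and Shea.} By \eqref{eq:ode},
\[
\int\Gamma_m(y-x)\,d\nu(y)=N(x)+\frac{m^2}{\rho^2}\int\Gamma_m(y-x)N(y)\,dy .
\]
Each $\Gamma_m$ has constant sign, and therefore
\[
|c_m(x)|\leq\frac{\rho^2}{|\rho^2-m^2|}+1-N(x).
\]
Also $c_m(x)=O(1/|m|)$ uniformly in $x$, by \eqref{eq:mass}. Choose $x_j$ with $N(x_j)\to1$. Along a subsequence, $u(x_j,\cdot)$ converges in $L^2(\T)$ to a real function $v=\sum v_me^{im\theta}$ with
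\[
|v_m|\leq\frac{\rho^2}{|\rho^2-m^2|},\qquad\|v\|_1\geq\frac2\kappa-1 .
\]

{\bf Step 2: Averaging over the Phase.} Write $v=v_0+\re\Phi$, where $\Phi=2\sum_{m\geq1}v_me^{im\theta}$. Then
\[
\|\Phi\|_2^2\leq2\|h\|_2^2=\frac{\pi^2\rho^2}{\sin^2\pi\rho}\Big(1+\frac{\sin2\pi\rho}{2\pi\rho}\Big),
\]
and so
\[
\frac2\pi\|\Phi\|_2\leq\frac{2\rho}{|\sin\pi\rho|}+\frac1\pi .
\]
Let $|t|\leq\pi/(2\rho)$. Since $|v_m|\leq\rho/|m-\rho|$ for $m\geq1$,
\[
\|\Phi(\cdot+t)-e^{i\rho t}\Phi\|_2^2\leq4\rho^2\sum_m\min\Big(t^2,\frac{4}{(m-\rho)^2}\Big)\leq4\rho^2(t^2+8|t|)\leq64\rho .
\]
Hence
\[
\|\re\Phi\|_1=\|\re\Phi(\cdot+t)\|_1\leq\|\re(e^{i\rho t}\Phi)\|_1+8\sqrt\rho .
\]
The mean of $|\re(e^{i\rho t}\Phi)|$ over $|t|\leq\pi/(2\rho)$ equals $\frac2\pi|\Phi|$. Since $|v_0|\leq1$ and $\rho\geq1$, we conclude that
\[
\frac2\kappa\leq1+\|v\|_1\leq2+\frac1\pi+\frac{2\rho}{|\sin\pi\rho|}+8\sqrt\rho\leq\frac{2\rho}{|\sin\pi\rho|}+12\sqrt\rho .
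\]
Letting $\kappa$ decrease to $K(f)$ gives the first inequality of the theorem. The second holds because $k(\rho)\leq|\sin\pi\rho|/\rho$.
\end{proof}

\subsection*{Concluding Remarks}
The proof of Theorem \ref{Th:main} uses the closeness of $\rho$ to an integer in two ways. The resonant mode confines the endpoints of the extremal arcs to small neighborhoods of the points $\theta_\alpha$, where Proposition \ref{Prop:pos} applies. It also makes $H$ large compared with the constant in Theorem \ref{Th:compare}. Neither feature is present at an order such as $3/2$, and there \eqref{eq:conj} remains open as far as we know.

Proposition \ref{Prop:pos} holds for every $n$, but our error estimates depend on $n$. It would be interesting to know whether $\eta_n$ can be bounded away from zero. Theorems \ref{Th:main} and \ref{Th:large} do place limits on a counterexample to \eqref{eq:conj}. Its order must stay outside the intervals $(n-\eta_n,n+\eta_n)$, and it can undercut $k(\rho)$ by a factor of at most $1+6/\sqrt\rho$.

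\begin{thebibliography}{99}

\bibitem{AB}
J. M. Anderson and A. Baernstein II, \emph{The size of the set on which a meromorphic function is large}, Proc. London Math. Soc. (3) 36 (1978), 518--539.

\bibitem{Baernstein}
A. Baernstein II, \emph{Proof of Edrei's spread conjecture}, Proc. London Math. Soc. (3) 26 (1973), 418--434.

\bibitem{DS}
D. Drasin and D. F. Shea, \emph{P\'olya peaks and the oscillation of positive functions}, Proc. Amer. Math. Soc. 34 (1972), 403--411.

\bibitem{Edrei}
A. Edrei, \emph{Sums of deficiencies of meromorphic functions}, J. Analyse Math. 14 (1965), 79--107.

\bibitem{EF59}
A. Edrei and W. H. J. Fuchs, \emph{On the growth of meromorphic functions with several deficient values}, Trans. Amer. Math. Soc. 93 (1959), 292--328.

\bibitem{EF60}
A. Edrei and W. H. J. Fuchs, \emph{The deficiencies of meromorphic functions of order less than one}, Duke Math. J. 27 (1960), 233--249.

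\bibitem{GO}
A. A. Goldberg and I. V. Ostrovskii, ``Value Distribution of Meromorphic Functions,'' Transl. Math. Monogr. 236, Amer. Math. Soc., Providence, RI, 2008.

\bibitem{Hayman}
W. K. Hayman, ``Meromorphic Functions,'' Clarendon Press, Oxford, 1964.

\bibitem{HW}
S. Hellerstein and J. Williamson, \emph{Entire functions with negative zeros and a problem of R. Nevanlinna}, J. Analyse Math. 22 (1969), 233--267.

\bibitem{Langford}
J. J. Langford, \emph{PDE comparison principles for Robin problems}, arXiv preprint, November 2020.

\bibitem{MS}
J. Miles and D. F. Shea, \emph{An extremal problem in value-distribution theory}, Quart. J. Math. Oxford Ser. (2) 24 (1973), 377--383.

\bibitem{Nevanlinna}
R. Nevanlinna, ``Le th\'eor\`eme de Picard--Borel et la th\'eorie des fonctions m\'eromorphes,'' Gauthier-Villars, Paris, 1929.

\bibitem{Pfluger}
A. Pfluger, \emph{Zur Defektrelation ganzer Funktionen endlicher Ordnung}, Comment. Math. Helv. 19 (1946), 91--104.

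\bibitem{Nagy}
B. Sz.-Nagy, \emph{\"Uber gewisse Extremalfragen bei transformierten trigonometrischen Entwicklungen. I}, Ber. Verh. S\"achs. Akad. Wiss. Leipzig 90 (1938), 103--134.

\end{thebibliography}
\end{document}
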